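\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\bM}{\mathbf M}
\newcommand{\bF}{\mathbf F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\pr}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title{Analytic submanifolds as singular sets of mean curvature flow}
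\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every real-analytic submanifold of $\R^{n+1}$ of dimension $1\le k\le n-1$ is, near each of its points, the singular set of a mean convex mean curvature flow for the Euclidean metric. In particular, every analytic space curve is locally a curve of neck singularities. We also show that there is a global obstruction: when $k>n/2$, no open piece of a generic closed analytic $k$-submanifold lies in the singular set of a closed mean convex flow. The construction rests on a Carleman estimate whose weight acts on the degree of Taylor coefficients along the singular set.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The singular set of a mean convex mean curvature flow (MCF) in $\R^{n+1}$ is small and regular. It has dimension at most $n-1$ by White \cite{W00}, and it is rectifiable by Colding--Minicozzi \cite{CM16a}. Sun--Wang--Xue \cite{SWX} showed that its degenerate $k$-cylindrical part is locally contained in a $k$-dimensional $C^{2,\alpha}$-submanifold, whose curvature is recorded in the asymptotic profile of the flow. Much less is known about which submanifolds actually occur. The ``marriage ring'' collapses to a round circle, and to our knowledge every singular curve found so far in Euclidean $\R^3$ is part of an orbit of a one-parameter group of isometries. A question attributed to Colding--Minicozzi, Ilmanen and White asks whether arbitrary curves can occur; see the introductions of \cite{Ts,Ch}. In this paper we answer the local form of this question for all analytic submanifolds, in every dimension.

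We use the terminology of \cite{SWX}. Let $n\ge2$ and $1\le k\le n-1$. A singularity $(X_\circ,t_\circ)$ of a flow $\bM$ is \textbf{$k$-cylindrical} if the rescaled flow $e^{\tau/2}(\bM(t_\circ-e^{-\tau})-X_\circ)$ converges locally smoothly, as $\tau\to\infty$, to a rotation of
\[
\cC_{n,k}=S^{n-k}\big(\sqrt{2(n-k)}\big)\times\R^k .
\]
It is \textbf{degenerate} if the convergence is exponential in $\tau$. The set of degenerate $k$-cylindrical singularities is denoted by $\cS_k(\bM)_+$.

\begin{theorem}\label{thm:main}
Let $\Gamma\subset\R^{n+1}$ be an embedded real-analytic submanifold of dimension $1\le k\le n-1$, and let $X_\circ\in\Gamma$. There are an open neighborhood $U$ of $X_\circ$, a time $t_1<0$, and a smooth mean curvature flow $\bM(t)$, $t\in(t_1,0)$, of properly embedded hypersurfaces of $U$ with the following properties.
\begin{enumerate}[label={\normalfont(\roman*)}]
\item Each $\bM(t)$ is diffeomorphic to $S^{n-k}\times B^k$ and has positive mean curvature.
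\item For $X\in\bM(t)$ we have $\dist(X,\Gamma)=\sqrt{2(n-k)|t|}+O(|t|)$.
\item After extending $\bM$ by the empty set for $t\ge0$, we obtain a unit-regular Brakke flow in $U$ whose singular set is exactly
\[
\cS_k(\bM)_+=(\Gamma\cap U)\times\{0\}.
\]
\end{enumerate}
\end{theorem}

The ambient metric here is Euclidean, and no symmetry or curvature condition is imposed on $\Gamma$. The case $n=2$ reads as follows.

\begin{corollary}
Every point of an embedded real-analytic curve in $\R^3$ lies in an open subarc which is the singular set of a mean convex mean curvature flow in an open subset of $\R^3$.
\end{corollary}

Our second theorem shows that the situation is different for closed flows. Let $\Gamma_\circ\subset\R^{n+1}$ be a closed connected real-analytic $k$-submanifold. Fix a bounded connected neighborhood of $\Gamma_\circ$ in its complexification in $\C^{n+1}$, and let $\cO$ be the Banach space of bounded holomorphic functions on it that are real on $\Gamma_\circ$. Maps in $\cO^{n+1}$ near the inclusion are analytic embeddings of $\Gamma_\circ$. We call a map $F:\Gamma_\circ\to\R^{n+1}$ \textbf{realizable} if $F$ maps some nonempty open set into the spatial singular set of the level set flow of a smooth compact domain with strictly mean convex boundary.

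\begin{theorem}\label{thm:global}
\begin{enumerate}[label={\normalfont(\roman*)}]
\item If $k>n/2$, the realizable maps form a meagre subset of $\cO^{n+1}$.
\item For every $k\ge1$, the realizable maps form a meagre subset of $C^\infty(\Gamma_\circ,\R^{n+1})$.
\end{enumerate}
\end{theorem}

For example, a generic closed analytic surface in $\R^4$ is near each of its points the singular set of a mean convex flow, but none of these flows is part of a closed mean convex flow.

\begin{remark}
Suppose that $\Gamma$ is the graph of $\mathbf q(y)+O(|y|^3)$ over $\R^k$, where $\mathbf q$ is a quadratic form with values in $\R^{n-k+1}$. For the flow constructed below, the graphical function of the rescaled flow at the origin is, on compact sets,
\[
e^{-\tau/2}\langle\mathbf q(y)-2\tr\mathbf q,\theta\rangle+o(e^{-\tau/2}),
\]
where $\theta$ is the unit normal of the cylinder. These are the profiles that determine the curvature of the singular set in \cite{SWX}. So each of them occurs at a point where $\cS_k(\bM)_+$ is a $k$-manifold.
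\end{remark}

\begin{remark}
Theorem \ref{thm:main} is local in space and time. We do not construct a closed flow with a non-round singular curve in $\R^3$, and Theorem \ref{thm:global}\,(i) just fails to cover $(n,k)=(2,1)$. We also do not settle the conjecture of \cite{SWX} that $\cS_k(\bM)_+$ can be a nonsmooth variety.
\end{remark}

\subsection{Prescribing singular sets}
The closest earlier result is due to Tsiamis \cite{Ts}. For any closed set $K\subset\R^k$, he constructed a mean convex ancient flow whose first singular set is $K\times\{0\}$, with respect to a smooth Riemannian metric close to the Euclidean one. This parallels Simon's construction of stable minimal hypersurfaces \cite{Si}. In both works the metric is chosen so as to absorb the error of an approximate solution. In Euclidean $\R^3$, Chen \cite{Ch} studied the problem of prescribing finite first singular sets. Lu Wang \cite{LW} constructed non-round cylindrical ends of self-shrinkers, which collapse to straight rays. Singular sets of positive dimension are exceptional: Daniels-Holgate--Hershkovits--Sz\'ekelyhidi \cite{DHS} proved that a generic closed mean convex flow has finitely many singularities.

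For nonlinear wave equations, solutions that blow up on a prescribed analytic spacelike hypersurface are given by convergent series; see Kichenassamy--Littman \cite{KL}. In the parabolic case one meets the backward heat equation, whose series solution diverges for general analytic data. That analytic final states can nevertheless be reached by boundary control was shown for one-dimensional heat equations by Martin--Rosier--Rouchon \cite{MRR} and Laurent--Rosier \cite{LR}. Theorem \ref{thm:main} can be viewed as such a statement for a quasilinear equation at its singular time.

\subsection{Sketch of the proof}
We write the flow as the graph of a function $v(\theta,y,\tau)$ over the shrinking round tube around $\Gamma$, where $\theta\in S^{n-k}$ and $y$ is an unscaled coordinate on $\Gamma$. With $r=e^{-\tau/2}=\sqrt{-t}$, the leading part of the equation is
\[
\pr_\tau v=Lv+r^2g^{ij}(y)\pr_i\pr_jv,
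\]
where $L$ is the Jacobi operator of the shrinking sphere. We need a solution that decays as $\tau\to\infty$. Approximate solutions with error $O(r^\gamma)$ exist for every $\gamma$, but errors of this size cannot be removed directly. Each unstable mode of $L$ obeys a heat equation in $y$ whose final value is prescribed.

\subsubsection{Reducing the error to $e^{-c/|t|}$}
This is the main step. Since $\Gamma$ is analytic, we can expand in Taylor series in $y$, and at time $\tau$ we impose the equation only on the coefficients of degree $l\lesssim r^{-2}$. We give degree $l$ the weight $e^{-Kr^2(l+1)^2}$, where $K$ is large. Time-dependent exponential weights are familiar from Foias--Temam \cite{FT}; ours has the opposite sign, and this has two uses.

First, the weight is submultiplicative, so the nonlinear terms can be estimated in a Banach algebra with no loss in the radius of analyticity. Second, it gives a positive commutator in the sense of H\"ormander \cite{Ho}, and hence a right inverse for the linearized operator. In effect, a stable spherical mode is solved backward in time while $Kr^2l^2$ exceeds its decay rate, and forward afterwards. The gain from the commutator is exactly enough to absorb the second order terms of size $r$ created by the curvature of $\Gamma$. The remaining error vanishes to order about $r^{-2}$ at $y=0$, so it is $O(e^{-c/|t|})$ by the Schwarz lemma.

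\subsubsection{Removing the error}
An error of this size is comparable to the heat kernel at distance $\sqrt c$. It can therefore be cancelled from the boundary of a smaller ball, by the null-controllability method of Fursikov--Imanuvilov \cite{FI}. We prove the required Carleman estimate on the collapsing tube.

\subsubsection{The global obstruction}
Up to precision $2^{-J}$, a bounded family of closed mean convex flows has at most $\exp(CJ^{1+n/2})$ different arrival times. A ball of analytic $k$-submanifolds has at least $\exp(cJ^{1+k})$ different members. Comparisons of this kind go back to Kolmogorov and Vitushkin; see \cite{KT}. Our upper bound uses the iterated covering familiar from exponential attractors \cite{EMZ}.

\subsection{Organization of the paper}
Section \ref{sec:prelim} sets up the equation and the function spaces. Section \ref{sec:taylor} proves the Carleman estimate for Taylor coefficients, and Section \ref{sec:exp} uses it to construct an exponentially accurate tube. Theorems \ref{thm:main} and \ref{thm:global} are proved in Sections \ref{sec:exact} and \ref{sec:global}. Appendix \ref{app} contains the commutator estimates.

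\section{Preliminary}\label{sec:prelim}

\subsection{Graphs over tubes}
Put $m=n-k\ge1$, $\varrho=\sqrt{2m}$ and $r=e^{-\tau/2}=\sqrt{-t}$. Let $S^m\subset\R^{m+1}$ be the unit sphere, $B_s\subset\R^k$ the ball of radius $s$, and $\D_s\subset\C^k$ the polydisc of radius $s$.

Choose an analytic parametrization $F(y)$ of $\Gamma$ with $F(0)=X_\circ$, whose induced metric $g$ satisfies $g_{ij}(0)=\delta_{ij}$. Choose an analytic orthonormal normal frame $E_1,\dots,E_{m+1}$, and set
\[
\bF(x,y)=F(y)+\sum_a x_aE_a(y).
\]
Let $G$ be the pull-back of the Euclidean metric by $\bF$. Along $x=0$ it equals $dx^2+g$. Dilating $\Gamma$ by $\lambda$ replaces $F(y),E_a(y)$ by $\lambda F(y/\lambda),E_a(y/\lambda)$, and Theorem \ref{thm:main} is invariant under dilation. So we may assume that $G$ extends holomorphically to $\{|x|<1\}\times\D_4$, and is as close to the identity there as we wish.

To a small function $v(\theta,y,\tau)$ we associate the hypersurfaces
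\[
\bM_v(t)=\big\{\bF\big(r(\varrho+v(\theta,y,\tau))\theta,\ y\big)\big\}.
\]
We let $D$ stand for the list of vector fields $r\pr_{y_i}$ and $\theta_a\pr_{\theta_b}-\theta_b\pr_{\theta_a}$, and $D^\nu$ for a product of $|\nu|$ of them. We write $J^1v=(v,Dv)$ and $J^2v=(v,Dv,D^2v)$. Finally, set
\[
L=\frac1{2m}\Delta_\theta+1,\qquad P_0=\pr_\tau-L-r^2g^{ij}(y)\pr_i\pr_j .
\]
The eigenvalues of $L$ are rational, and $L\theta_a=\theta_a/2$.

\begin{lemma}\label{lem:equation}
For small $r$ and $J^1v$, the family $\bM_v$ is a mean curvature flow if and only if
\[
\cE(v):=\pr_\tau v-\sum_{|\nu|=2}a_\nu(\theta,y;r,J^1v)D^\nu v-b(\theta,y;r,J^1v)=0 .
\]
Here $a_\nu(\theta,y;\zeta)$ and $b(\theta,y;\zeta)$ are smooth, and holomorphic in $y\in\D_4$ and $|\zeta|<\eps_\circ$, for some $\eps_\circ>0$. If the argument $r$ of $a_\nu$ and $b$ is set equal to $0$, then $v=0$ is a solution, with linearized operator $P_0$. Moreover,
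\begin{equation}\label{eq:E0}
\cE(0)=-r\langle H(y),\theta\rangle+O(r^2),
\end{equation}
where $H$ is the mean curvature vector of $\Gamma$ in the frame $E_a$.
\end{lemma}

\begin{proof}
Let $h=|x|-r(\varrho+v(x/|x|,y,\tau))$. Then $r\,\pr_th=(\varrho+v)/2-\pr_\tau v$, so $\{h=0\}$ moves by mean curvature if and only if, on this set,
\[
\pr_\tau v=\frac{\varrho+v}2-r\Big(G^{AB}-\frac{\nabla^Ah\,\nabla^Bh}{|\nabla h|^2}\Big)\nabla_A\nabla_Bh .
\]
On $\{h=0\}$, the coordinate derivatives $\pr h$ are polynomials in $\theta$, $(\varrho+v)^{-1}$ and $Dv$. The same holds for $r\pr^2h$, with an additional term linear in $D^2v$. The metric $G$ and its Christoffel symbols are evaluated at $(r(\varrho+v)\theta,y)$, and the latter are multiplied by $r$. This gives the stated form.

Setting the argument $r$ to zero removes the Christoffel symbols and replaces $G$ by $dx^2+g$. Up to terms quadratic in $J^2v$, the right-hand side becomes
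\[
\frac{\varrho+v}2-\frac m{\varrho+v}+\frac{\Delta_\theta v}{\varrho^2}+r^2g^{ij}\pr_i\pr_jv ,
\]
which vanishes at $v=0$ and linearizes to $Lv+r^2g^{ij}\pr_i\pr_jv$. Lastly, the round tube of radius $s$ has mean curvature $m/s-\langle H,\theta\rangle+O(s)$, which gives \eqref{eq:E0}.
\end{proof}

\subsection{Approximate solutions of finite order}
We call a function of $(\theta,y,\tau)$ \textbf{admissible} if, for large $\tau$, it is smooth, holomorphic in $y\in\D_3$, real for real $y$, and bounded together with each of its derivatives.

\begin{lemma}\label{lem:formal}
For every $\gamma>0$ there is a function $v_0$ such that $r^{-1}v_0$ and $r^{-\gamma-2}\cE(v_0)$ are admissible.
\end{lemma}

\begin{proof}
We take $v_0=\sum_{j=1}^Jr^jV_j$. Each $V_j$ is a polynomial in $\tau$, whose coefficients are smooth in $\theta$ and holomorphic in $y\in\D_4$. By Lemma \ref{lem:equation} and Taylor expansion, the coefficient of $r^j$ in $\cE(v_0)$ is
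\[
(\pr_\tau-j/2-L)V_j-W_j ,
\]
where $W_j$ is a polynomial of the same kind depending only on $V_1,\dots,V_{j-1}$. We make it vanish by integrating in $\tau$ on the kernel of $L+j/2$, and by using the finite sum $-\sum_i(L+j/2)^{-i-1}\pr_\tau^iW_j$ on its orthogonal complement. By \eqref{eq:E0} we can take $V_1=-\langle H,\theta\rangle$, which does not depend on $\tau$. Any $J\ge\gamma+2$ then gives the conclusion.
\end{proof}

From now on we fix
\begin{equation}\label{eq:exponents}
q=n+2,\qquad M=2q+4,\qquad \text{an irrational number }\gamma>M+8,
\end{equation}
and a corresponding $v_0$. Expanding around $v_0$ gives
\begin{equation}\label{eq:expand}
\cE(v_0+w)=\cE(v_0)+Pw-Q(w),\qquad P=P_0-rR,\qquad Rw=\sum_{|\nu|\le2}D^\nu(c_\nu w),
\end{equation}
with admissible $c_\nu$. The remainder $Q(w)$ is affine in $D^2w$. It is a power series in $J^2w$ with no constant or linear term, which converges for small $J^1w$, uniformly in $\tau$ and $y\in\D_3$ and together with its $\theta$-derivatives.

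Consider a Banach algebra in which the coefficients of this series have norms growing at most geometrically. If $\|J^1w_1\|$ and $\|J^1w_2\|$ are small, then
\begin{equation}\label{eq:Q}
\begin{gathered}
Q(w_1)-Q(w_2)=\sum_{|\nu|\le2}Q_\nu\,D^\nu(w_1-w_2),\\
\|Q_\nu\|\le C\max_i\|J^1w_i\|\ \text{ if }|\nu|=2,\qquad \|Q_\nu\|\le C\max_i\|J^2w_i\|\ \text{ if }|\nu|\le1 .
\end{gathered}
\end{equation}

\subsection{A Hilbert space of power series}
We give $H^s(S^m)$ the norm $\|(1-\Delta_\theta)^{s/2}f\|_{L^2}$. For a formal series $f=\sum_\beta f_\beta(\theta)y^\beta$ with real coefficients, let $f_l$ be its homogeneous part of degree $l$, and set
\[
|f_l|_s^2=\sum_{|\beta|=l}\frac{\beta!}{l!}\|f_\beta\|_{H^s}^2,\qquad |f|_s^2=\sum_l|f_l|_s^2 .
\]
This defines a Hilbert space $\cH_s$, a vector-valued version of the Drury--Arveson space \cite{Ar}. The number $|f_l|_s$ is the Hilbert norm of the symmetric $l$-tensor representing $f_l$. Symmetrization does not increase this norm, and $H^q(S^m)$ is an algebra. Hence
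\begin{equation}\label{eq:product}
|f_l\,f'_j|_q\le C|f_l|_q|f'_j|_q,\qquad \|f_l(\cdot,y)\|_{H^s}\le|f_l|_s|y|^l\quad(y\in\C^k).
\end{equation}

Let $\Lambda$ act on degree $l$ as multiplication by $l+1$, and let $Y_i$ be multiplication by $y_i$. Then $\|Y_i\|\le1$. One computes $Y_i^*y^\beta=(\beta_i/|\beta|)y^{\beta-e_i}$ for $\beta\ne0$ and $Y_i^*1=0$, which gives
\begin{equation}\label{eq:shift}
\pr_i=Y_i^*(\Lambda-1),\qquad [Y_i^*,Y_j]=(\delta_{ij}-Y_jY_i^*)\Lambda^{-1}.
\end{equation}

\subsection{An energy identity}
Let $S(\tau)$ be symmetric and $A(\tau)$ antisymmetric on a fixed real Hilbert space. Expanding the square and integrating by parts, we have for smooth $u$ with compact support in $\tau$,
\begin{equation}\label{eq:energy}
\int\|(\pr_\tau+S+A)^*u\|^2\,d\tau\ge\int\|Su\|^2+\big\langle(\pr_\tau S+[A,S])u,u\big\rangle\,d\tau .
\end{equation}
The omitted term is $\int\|(\pr_\tau+A)u\|^2d\tau$.

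\subsection{Use of constants}
The letter $C$ and the symbol $\lesssim$ refer to constants that may depend on $n$, $\Gamma$, $v_0$ and the parameters already fixed. They never depend on $\tau$ or on the initial times $\tau_0,\tau_1$. The parameters are fixed in the order $K,\delta,\tau_0,d,\tau_1$. We also fix a smooth function $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$.

\section{A Carleman estimate for Taylor coefficients}\label{sec:taylor}

Let $K\ge1$ and $0<\delta\le1/(12K)$. We work on an interval $(\tau_0,\infty)$ on which $r\le\delta$. Define
\[
\psi=Kr^2\Lambda^2,\qquad N=1-\Delta_\theta+r^2\Lambda^2,\qquad \wt P=r^{-\gamma}e^{-\psi}\circ P\circ r^\gamma e^{\psi},
\]
and define $\wt P_0$ and $\wt R$ by the same conjugation. Let $\Pi_s=\Pi_s(\tau)$ be the projection onto the degrees for which $r^2\Lambda<s$.

A \textbf{test function} is a smooth function $u$, polynomial in $y$, such that each $u_l$ has compact support in $\{\tau>\tau_0:r^2(l+1)<4\delta\}$ and only finitely many $u_l$ are nonzero. In the next lemma and its proof, norms and adjoints are those of $\cH_{q+2}$.

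\begin{lemma}\label{lem:carleman1}
If $K$ is large, and then $\delta$ is small, every test function satisfies
\[
\int\|rNu\|^2\,d\tau\le\int\|\wt P^*u\|^2\,d\tau .
\]
\end{lemma}

\begin{proof}
\textbf{Step 1 (The conjugated operator).} Since $\pr_\tau\psi=-\psi$, we have
\[
\wt P_0=\pr_\tau+T,\qquad T=-L-\frac\gamma2-Kr^2\Lambda^2-B,\qquad B=r^2e^{-\psi}g^{ij}\pr_i\pr_j\,e^{\psi}.
\]
The operator $B$ lowers the degree by at most $2$, and $Kr^2(\Lambda+2)\le12K\delta\le1$ on the degrees present in $u$. So we may replace $B$ by $B\chi(Kr^2\Lambda)$ without changing $\wt P_0^*u$, and we do so.

Expand $g^{ij}=\sum_\beta g^{ij}_\beta y^\beta$, where $|g^{ij}_\beta|\lesssim2^{-|\beta|}$. By \eqref{eq:shift},
\[
B=r^2\sum_{i,j,\beta}g^{ij}_\beta\,Y^\beta Y_i^*Y_j^*\,\sigma_\beta(\Lambda),
\]
where, with $s=|\beta|-2\ge-2$,
\[
\sigma_\beta(\lambda)=(\lambda-1)(\lambda-2)\,\chi(Kr^2\lambda)\,e^{-Kr^2(2\lambda s+s^2)} .
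\]
On the support of the cutoff we have $Kr^2\le Kr^2\lambda\le3$, so the exponential factor is at most $e^{12}$. Thus, for $\lambda\ge1$,
\[
|\sigma_\beta|+|\pr_\tau\sigma_\beta|+\lambda|\pr_\lambda\sigma_\beta|\le C(1+|\beta|)^2\lambda^2
\]
with an absolute constant $C$. We apply Lemma \ref{lem:words} to each term and sum over $\beta$. This gives a constant $C_1\ge1$, independent of $K$ and $\delta$, such that
\begin{equation}\label{eq:B}
\begin{aligned}
\|Bu\|+\|B^*u\|&\le C_1r^2\|\Lambda^2u\|,\\
|\langle(\pr_\tau B)u,u\rangle|&\le C_1r^2\|\Lambda u\|^2,\\
r^2|\langle[\Lambda^2,B^*]u,u\rangle|+|\langle[B,B^*]u,u\rangle|&\le C_1r^4\|\Lambda^{3/2}u\|^2 .
\end{aligned}
\end{equation}

\noindent\textbf{Step 2 (The positive commutator).} Let $S$ and $A$ be the symmetric and antisymmetric parts of $T$. The operator $L$ is symmetric and commutes with $\Lambda$, $B$ and $B^*$. Hence
\[
2[A,S]=[T,T^*]=Kr^2\big([\Lambda^2,B^*]+[B,\Lambda^2]\big)+[B,B^*],
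\]
where the two terms in parentheses are adjoint to each other. Moreover,
\[
\langle(\pr_\tau S)u,u\rangle=Kr^2\|\Lambda u\|^2-\langle(\pr_\tau B)u,u\rangle .
\]
Since $r^2\Lambda<4\delta$ on $u$, \eqref{eq:B} gives
\[
\big\langle(\pr_\tau S+[A,S])u,u\big\rangle\ge(K-C_1-4C_1K\delta)\,\|r\Lambda u\|^2 .
\]
We fix $K=4C_1$ and require $\delta\le1/(16C_1)$. Then \eqref{eq:energy} yields
\begin{equation}\label{eq:gain}
\int\|Su\|^2+\|r\Lambda u\|^2\,d\tau\le\int\|\wt P_0^*u\|^2\,d\tau .
\end{equation}

\noindent\textbf{Step 3 (Second derivatives).} As $\gamma$ is irrational, $L+\gamma/2$ is invertible. By \eqref{eq:B},
\[
\|Nu\|\lesssim\|(L+\gamma/2)u\|+r^2\|\Lambda^2u\|\lesssim\|Su\|+r^2\|\Lambda^2u\| .
\]
We multiply by $r$ and use $r\le\delta$ and $r^2\Lambda<4\delta$. The result is $\|rNu\|\lesssim\delta(\|Su\|+\|r\Lambda u\|)$. With \eqref{eq:gain}, this shows
\begin{equation}\label{eq:second}
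\int\|rNu\|^2\,d\tau\le C\delta^2\int\|\wt P_0^*u\|^2\,d\tau ,
\end{equation}
where $C$ does not depend on $\delta$.

\smallskip
\noindent\textbf{Step 4 (Absorbing the curvature terms).} We have
\[
N^{-1}\Pi_{4\delta}\wt R=\sum_{|\nu|\le2}\big(N^{-1}\Pi_{4\delta}\,e^{-\psi}D^\nu e^\psi\big)\big(e^{-\psi}c_\nu e^\psi\big).
\]
The second factor is bounded. Indeed, $\|e^{-\psi}Y^\beta e^\psi\|\le1$, and the coefficient of $y^\beta$ in $c_\nu$ is $O(2^{-|\beta|})$ in $C^{q+2}(S^m)$.

The first factor is bounded as well. The rotation fields are controlled by $(1-\Delta_\theta)^{1/2}$, and $r\pr_i$ is controlled by $r\Lambda$. On the degrees concerned, a shift of degree by at most $2$ changes $\psi$ by $O(K\delta)=O(1)$. Both bounds are independent of $\delta$.

Taking adjoints gives $\|\wt R^*u\|\le C\|Nu\|$. Since $\wt P_0=\wt P+r\wt R$, the lemma follows from \eqref{eq:second} once $\delta$ is small.
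\end{proof}

We now fix $K$ and $\delta$. For a formal series $f$, define the $\tau$-dependent norm
\[
[f]=\sum_{l\ge0}e^{-Kr^2(l+1)^2}|f_l|_q .
\]
We have $(l+j+1)^2\ge(l+1)^2+(j+1)^2-1$ and $Kr^2\le1$. So \eqref{eq:product} gives
\begin{equation}\label{eq:algebra}
[ff']\le C[f][f'] .
\end{equation}
If $f$ is holomorphic in $y\in\D_3$, then $[f]\lesssim\sup_{y}\|f(\cdot,y)\|_{H^q}$ by the Cauchy estimates. Set
\[
\|f\|_*^2=\int_{\tau_0}^\infty r^{-2\gamma-2}[f]^2\,d\tau .
\]

\begin{proposition}\label{prop:inverse1}
There is a linear operator $f\mapsto w=\cG f$, defined when $\|f\|_*<\infty$, such that $w=\Pi_{3\delta}w$ and $\Pi_\delta(Pw-f)=0$ for almost every $\tau>\tau_0$, and
\begin{equation}\label{eq:inverse1}
\sup_{\tau>\tau_0}r^{3-\gamma}[J^1w]+\Big(\int_{\tau_0}^\infty r^{6-2\gamma}\big([J^2w]+[\pr_\tau w]\big)^2d\tau\Big)^{1/2}\lesssim\|f\|_* .
\end{equation}
\end{proposition}

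\begin{proof}
Let $\tilde f=r^{-\gamma}e^{-\psi}f$, so that $\int r^{-2}|\tilde f|_q^2\,d\tau\le\|f\|_*^2$. For a test function $u$, Lemma \ref{lem:carleman1} gives
\[
\Big|\int\langle\tilde f,u\rangle_{q+2}\,d\tau\Big|\le\int|\tilde f|_q\,|Nu|_{q+2}\,d\tau\le\|f\|_*\,\|\wt P^*u\|_{L^2(\cH_{q+2})} .
\]
By the Riesz theorem, there is a unique $\hat w$ in the closure of $\{\wt P^*u\}$ in $L^2(\cH_{q+2})$ such that
\[
\int\langle\hat w,\wt P^*u\rangle_{q+2}\,d\tau=\int\langle\tilde f,u\rangle_{q+2}\,d\tau
\]
for all test functions. It depends linearly on $f$ and has norm at most $\|f\|_*$. The identity says that $(\wt P\hat w)_l=\tilde f_l$ in the sense of distributions wherever $r^2(l+1)<4\delta$.

Set $\tilde w=\chi(r^2\Lambda/\delta)\hat w$ and $w=r^\gamma e^\psi\tilde w$. Then $w=\Pi_{3\delta}w$. The operator $P$ lowers the degree by at most $2$, and $\delta+2r^2<2\delta$. Therefore the cutoff does not affect $\Pi_\delta Pw$, and $\Pi_\delta(Pw-f)=0$.

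On the degrees in question $r^2\Lambda^2\lesssim r^{-2}$, so the equation for $\hat w$ gives
\[
|\pr_\tau\tilde w|_q\lesssim|\tilde f|_q+r^{-2}|\hat w|_{q+2}.
\]
Thus $r^2|\pr_\tau\tilde w|_q$ and $|\tilde w|_{q+2}$ have $L^2$ norm $\lesssim\|f\|_*$. Since
\[
\Big|\frac d{d\tau}\big(r^2|\tilde w|_{q+1}^2\big)\Big|\le r^2|\tilde w|_{q+1}^2+2r^2|\pr_\tau\tilde w|_q\,|\tilde w|_{q+2},
\]
we also get $\sup r|\tilde w|_{q+1}\lesssim\|f\|_*$.

At most $r^{-2}$ degrees are present in $w$, so passing from $\ell^2$ to $\ell^1$ costs a factor $r^{-1}$. Each $r\pr_i$ costs another factor $Cr^{-1}$, and $\psi\lesssim r^{-2}$. Hence
\begin{gather*}
[J^1w]\lesssim r^{\gamma-2}|\tilde w|_{q+1},\qquad [J^2w]\lesssim r^{\gamma-3}|\tilde w|_{q+2},\\
[\pr_\tau w]\lesssim r^{\gamma-3}\big(r^2|\pr_\tau\tilde w|_q+|\tilde w|_q\big).
\end{gather*}
This proves \eqref{eq:inverse1}.
\end{proof}

\section{An exponentially accurate collapsing tube}\label{sec:exp}

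For a function on $\Omega\times I$, where $\Omega=S^m\times B_s$ and $I$ is an interval of $\tau$, we write
\[
\|z\|_{X}=\|z\|_{L^2(I;H^{q+2}(\Omega))}+\|z\|_{L^\infty(I;H^{q+1}(\Omega))}+\|\pr_\tau z\|_{L^2(I;H^q(\Omega))}.
\]
These Sobolev norms use ordinary, unscaled derivatives in $\theta$ and $y$. We abbreviate the norm of $L^2(I;H^q(\Omega))$ by $\|\cdot\|_{L^2H^q}$.

\begin{proposition}\label{prop:exp}
There are $c>0$, $\tau_0$, and a function $w$ on $S^m\times B_{1/8}\times(\tau_0,\infty)$ such that
\[
\|r^{3-\gamma}w\|_X<\infty,\qquad \big\|e^{c/r^2}\,\cE(v_0+w)\big\|_{L^2H^q}<\infty .
\]
\end{proposition}

\begin{proof}
Consider the map
\[
f\longmapsto\Pi_\delta\big(Q(\cG f)-\cE(v_0)\big)
\]
on the ball $\|f\|_*\le1$. By Lemma \ref{lem:formal}, $[\cE(v_0)]\lesssim r^{\gamma+2}$, so $\|\cE(v_0)\|_*\to0$ as $\tau_0\to\infty$.

By \eqref{eq:algebra} and \eqref{eq:inverse1}, we can apply \eqref{eq:Q} in the norm $[\,\cdot\,]$ when $\tau_0$ is large. In each product in \eqref{eq:Q}, one factor is controlled by the supremum in \eqref{eq:inverse1}, and the other by the integral. Therefore
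\[
\|Q(\cG f_1)-Q(\cG f_2)\|_*\lesssim r(\tau_0)^{2(\gamma-3)-(\gamma+1)}\|f_1-f_2\|_* .
\]
Since $\gamma>7$ and $Q(0)=0$, the map is a contraction of the ball for large $\tau_0$. Let $f$ be its fixed point and $w=\cG f$. By \eqref{eq:expand} and Proposition \ref{prop:inverse1},
\begin{equation}\label{eq:vanish}
\Pi_\delta\,\cE(v_0+w)=0\qquad\text{for almost every }\tau>\tau_0 .
\end{equation}

The function $w$ is a polynomial in $y$. On its degrees,
\[
e^{Kr^2(l+1)^2}\le e^{3K\delta(l+1)}\le2^{l+1}.
\]
So \eqref{eq:product} shows that $\|w(\cdot,y)\|_{H^q}\le2[w]$ on the complex ball $|y|\le1/2$. The same holds for $J^1w$, $J^2w$ and $\pr_\tau w$. The Cauchy estimates and \eqref{eq:inverse1} now give $\|r^{3-\gamma}w\|_X<\infty$.

These bounds also show that $\cE(v_0+w)$ is an $H^q(S^m)$-valued holomorphic function on this ball, and that its supremum $h(\tau)$ belongs to $L^2(\tau_0,\infty)$. By \eqref{eq:vanish}, it vanishes at $y=0$ to order at least $\delta r^{-2}-1$. The Schwarz lemma on complex lines through the origin gives
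\[
\sup_{|y|\le1/4}\|\cE(v_0+w)(\cdot,y)\|_{H^q}\le2^{1-\delta/r^2}h(\tau).
\]
Applying the Cauchy estimates once more proves the proposition with $c=\delta\log2$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:exact}

From here on $y$ is real. For small $d>0$, choose $y_\circ\in\R^k$ with $|y_\circ|=6d$, and set
\[
\varphi(y)=100d^2-|y-y_\circ|^2,\qquad \Phi=r^{-2}\varphi .
\]
On $B_{3d}$ we have $19d^2\le\varphi\le91d^2$. We require $100d^2\le c$ and $3d<1/8$.

\subsection{Solving the linearized equation for exponentially small data}

\begin{lemma}\label{lem:inverse2}
If $d$ is small, and then $\tau_1$ is large, there is a linear operator $f\mapsto z=\cG'f$ such that, on $S^m\times B_{2d}\times(\tau_1,\infty)$,
\[
Pz=f,\qquad \|r^Me^\Phi z\|_X\lesssim\|e^\Phi f\|_{L^2H^q}.
\]
\end{lemma}

\begin{proof}
\textbf{Step 1 (The Carleman estimate).} We work on $S^m\times B_{3d}\times(\tau_1-1,\infty)$, where we may assume $r\le d$. Norms and adjoints are those of $L^2(d\theta\,d\mathrm{vol}_g)$, and $u$ is smooth with compact support. The operators $\nabla$ and $\Delta_g$ refer to $g$. Write
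\[
P=P_1-rR_1,\qquad P_1=\pr_\tau-L-r^2\Delta_g .
\]
Then $R_1$ has the same form as $R$. We have $e^\Phi P_1e^{-\Phi}=\pr_\tau+S+A$, where
\[
S=-L-r^2\Delta_g-r^{-2}\big(\varphi+|\nabla\varphi|^2\big),\qquad A=2\nabla\varphi\cdot\nabla+\Delta_g\varphi .
\]
Integration by parts gives
\begin{align*}
\big\langle(\pr_\tau S+[A,S])u,u\big\rangle={}&r^2\int\Big(-|\nabla u|^2-4\nabla^2\varphi(\nabla u,\nabla u)+(\Delta_g^2\varphi)u^2\Big)\\
&-r^{-2}\int\Big(\varphi+3|\nabla\varphi|^2+4\nabla^2\varphi(\nabla\varphi,\nabla\varphi)\Big)u^2 .
\end{align*}
For small $d$ we have $-4\nabla^2\varphi\ge7g$ and $|\nabla\varphi|^2\ge35d^2$ on $B_{3d}$. The gradient terms are then nonnegative, and the second line is at least $49d^2r^{-2}\|u\|^2$. It dominates the term containing $\Delta_g^2\varphi$ when $\tau_1$ is large. By \eqref{eq:energy},
\begin{equation}\label{eq:carleman2}
\int\|Su\|^2+d^2r^{-2}\|u\|^2\,d\tau\le\int\|(e^\Phi P_1e^{-\Phi})^*u\|^2\,d\tau .
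\end{equation}

In the rest of this step the constants do not depend on $d$. We have $|D\Phi|\lesssim d/r$ and $|D^2\Phi|\lesssim1$. The elliptic estimate
\[
\|D^2u\|\lesssim\|(L+r^2\Delta_g)u\|+\|u\|
\]
holds uniformly in $r\le1$, by integration by parts. Together with interpolation for the first derivatives, it gives
\begin{align*}
r\|(e^\Phi R_1e^{-\Phi})^*u\|&\lesssim r\big(\|D^2u\|+d^2r^{-2}\|u\|\big)\\
&\lesssim r\|Su\|+d^2r^{-1}\|u\|\ \le\ d\big(\|Su\|+dr^{-1}\|u\|\big).
\end{align*}
We fix $d$ so small that this term can be absorbed in \eqref{eq:carleman2}. Since $r\le d$, we obtain
\begin{equation}\label{eq:carleman3}
\int\|u\|^2\,d\tau\le4\int\|(e^\Phi Pe^{-\Phi})^*u\|^2\,d\tau .
\end{equation}

\noindent\textbf{Step 2 (Existence and regularity).} Extend $e^\Phi f$ to $S^m\times B_{3d}$ by a fixed bounded extension operator for $H^q$, and by zero for $\tau<\tau_1$. Call the result $\tilde f$. As in Proposition \ref{prop:inverse1}, \eqref{eq:carleman3} and the Riesz theorem give a distributional solution of
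\[
e^\Phi Pe^{-\Phi}\tilde z=\tilde f,\qquad \|\tilde z\|_{L^2}\lesssim\|\tilde f\|_{L^2},
\]
which depends linearly on $\tilde f$.

Near any point, with $r$ frozen at its value there, rescale $y$ by $r^2$, $\theta$ by $r$, and $\tau$ by $r^2$. Then $r^2e^\Phi Pe^{-\Phi}$ becomes a uniformly parabolic operator on a unit cylinder, and all derivatives of its coefficients are bounded uniformly. The standard interior estimate bounds the $X$-norm of the solution on a smaller cylinder by its $L^2$ norm and the $L^2H^q$ norm of the right-hand side.

Scaling back costs at most a factor $r^{-2(q+2)}=r^{-M}$. Summing over a cover of $S^m\times B_{2d}\times(\tau_1,\infty)$ by such cylinders with bounded overlap, we get $\|r^M\tilde z\|_X\lesssim\|\tilde f\|_{L^2H^q}$. Now set $z=e^{-\Phi}\tilde z$.
\end{proof}

\subsection{The exact solution}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $w$ be given by Proposition \ref{prop:exp}. By \eqref{eq:expand},
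\[
\cE(v_0+w+z)=\cE(v_0+w)+Pz-\big(Q(w+z)-Q(w)\big).
\]
It therefore suffices to find a fixed point of
\begin{equation}\label{eq:fixed}
f\longmapsto Q(w+\cG'f)-Q(w)-\cE(v_0+w)
\end{equation}
in the ball $\|e^\Phi f\|_{L^2H^q}\le1$, on $S^m\times B_{2d}\times(\tau_1,\infty)$. Since $\varphi\le c$, the norm of the last term tends to $0$ as $\tau_1\to\infty$.

Let $f_1,f_2$ lie in the ball, and put $z_i=\cG'f_i$. Since $\varphi\ge19d^2$, Lemma \ref{lem:inverse2} gives $\|r^{3-\gamma}(w+z_i)\|_X\lesssim1$. We apply \eqref{eq:Q} in the algebra $H^q(S^m\times B_{2d})$:
\[
Q(w+z_1)-Q(w+z_2)=\sum_{|\nu|\le2}Q_\nu D^\nu(z_1-z_2).
\]
Here $r^{3-\gamma}Q_\nu$ is bounded in $L^\infty H^q$ if $|\nu|=2$, and in $L^2H^q$ if $|\nu|\le1$. Commuting $e^\Phi$ with $D^\nu$ produces coefficients that are $O(r^{-2})$ together with all their derivatives. Hence
\[
\big\|e^\Phi\big(Q(w+z_1)-Q(w+z_2)\big)\big\|_{L^2H^q}\lesssim r(\tau_1)^{\gamma-5-M}\,\|e^\Phi(f_1-f_2)\|_{L^2H^q}.
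\]
By \eqref{eq:exponents}, the map \eqref{eq:fixed} is a contraction of the ball for large $\tau_1$.

We obtain a solution $v=v_0+w+z$ of $\cE(v)=0$, with $\|r^{3-\gamma}(v-v_0)\|_X<\infty$. As $q>n/2+2$, the function $J^2v$ is locally H\"older continuous in space and time. So $v$ is a classical solution, and it is smooth by Schauder theory. Moreover,
\begin{equation}\label{eq:small}
\|v(\cdot,\tau)\|_{C^2(S^m\times B_{2d})}\lesssim r .
\end{equation}

Choose $d'\in(0,d)$ so small that $\bF$ is a diffeomorphism from $\{|x|<d',\ |y|<d'\}$ onto an open set $U$, and $\dist(\bF(x,y),\Gamma)=|x|$ there. Let $\bM(t)$ be the part of $\bM_v(t)$ with $|y|<d'$. For $t<0$ close to $0$, this is a properly embedded mean curvature flow in $U$, and (ii) follows from \eqref{eq:small}.

Fix $y_1\in B_{d'}$ and put $y=y_1+ry'$. By \eqref{eq:small},
\[
r^{-1}\Big(\bF\big(r(\varrho+v)\theta,y\big)-F(y_1)\Big)=dF_{y_1}(y')+\varrho\sum_a\theta_aE_a(y_1)+O(r)
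\]
in $C^2$ on compact sets of $(\theta,y')$, uniformly in $y_1$. Thus the mean curvature of $\bM(t)$ is $r^{-1}(m/\varrho+O(r))$. This proves (i) for $t$ close enough to $0$.

The same formula, with interior estimates for the higher derivatives, shows that the rescaled flow at $(F(y_1),0)$ converges to a rotation of $\cC_{n,k}$ at the rate $e^{-\tau/2}$. So every point of $(\Gamma\cap U)\times\{0\}$ is a degenerate $k$-cylindrical singularity. The area of $\bM(t)$ tends to zero, so the extension by the empty set is a Brakke flow. By (ii), its support contains no other point at time $0$. Every other point of the support is smooth, so the flow is unit-regular. This proves (iii).
\end{proof}

\section{Proof of Theorem \ref{thm:global}}\label{sec:global}

Let $u$ be the arrival time of the level set flow of a smooth compact domain with strictly mean convex boundary. We use the comparison principle for level set flow \cite{ES} and the following theorem of Colding--Minicozzi \cite{CM16b}. The function $u$ is twice differentiable everywhere, and the singular points are its critical points. At each of them, $\nabla^2u$ is a negative multiple of the orthogonal projection onto a subspace of dimension at least $2$.

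Consequently, for each singular point $X$ there are a coordinate vector $e$ and an integer $i\ge1$ such that
\begin{equation}\label{eq:concave}
u(X+se)\le u(X)-s^2/i\qquad\text{for }|s|\le1/i .
\end{equation}

\subsection{Counting arrival times}

\begin{lemma}\label{lem:entropy}
There is a countable collection of compact subsets $\cV$ of the space of bounded continuous functions on $\R^{n+1}$ with the following properties.
\begin{enumerate}[label={\normalfont(\roman*)}]
\item Every arrival time as above agrees, near its singular set, with an element of some $\cV$.
\item For each $\cV$ there is $C$ such that, for every integer $J\ge1$, $\cV$ is covered by $\exp(CJ^{1+n/2})$ sets of diameter at most $C2^{-J}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each initial hypersurface $\Sigma$ has a $C^\infty$-neighborhood $\mathcal U$ and a time $T>0$ with the following property. On $[0,2T]$, the flows starting in $\mathcal U$ are smooth normal graphs over $\Sigma$, with uniform $C^4$ bounds and a uniform positive lower bound on the mean curvature. Countably many such $\mathcal U$ cover all initial data. Let $\cV$ be the closure of the set of functions $\max\{u,T\}$ coming from $\mathcal U$, extended by $T$ to $\R^{n+1}$. Then (i) holds. It remains to prove (ii), which also implies compactness.

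The difference $f$ of two graph functions solves a linear uniformly parabolic equation with uniformly H\"older coefficients. The maximum principle and the interior Schauder estimate give, for $0\le t<t+h\le T$,
\[
\|f(t+h)\|_{C^0}+\sqrt h\,\|\nabla f(t+h)\|_{C^0}\le C_0\|f(t)\|_{C^0}.
\]
Consider a family of these flows with $C^0$-diameter at most $\eta$ at time $t$, and subtract one of its members. At time $t+h$, record the values of the differences to precision $\eta/6$ on a $\sqrt h/(12C_0)$-net of $\Sigma$. There are at most $\exp(Ch^{-n/2})$ possible records. Flows with the same record are within $\eta/2$ of each other at time $t+h$.

Repeating this $J$ times with $h=T/J$, we divide $\mathcal U$ into at most $\exp(CJ^{1+n/2})$ families, each of diameter at most $C2^{-J}$ at time $T$.

Now suppose that two of the flows are within a small distance $\eta$ at time $T$. Since their speed is bounded below, the domain of each at time $T+C\eta$ is contained in the domain of the other at time $T$. By the comparison principle, the two functions $\max\{u,T\}$ differ by at most $C\eta$. This proves (ii).
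\end{proof}

\subsection{Counting submanifolds}

\begin{proof}[Proof of Theorem \ref{thm:global}]
Let $\mathcal X$ be $\cO^{n+1}$ in case (i), and $C^\infty(\Gamma_\circ,\R^{n+1})$ in case (ii). Fix a set $\cV$ from Lemma \ref{lem:entropy}, a coordinate vector $e$, an integer $i$, and a member $W$ of a countable base of nonempty open subsets of $\Gamma_\circ$. Let $\mathcal Z$ be the set of $F\in\mathcal X$ for which some $u\in\cV$ satisfies \eqref{eq:concave} at every point of $F(W)$. It is closed, because $\cV$ is compact.

For given $u$, $e$ and $i$, condition \eqref{eq:concave} is closed in $X$. By the Baire theorem on $\Gamma_\circ$, every realizable map therefore lies in one of the countably many sets $\mathcal Z$. We show that each $\mathcal Z$ has empty interior.

Suppose that $\mathcal Z$ contains a neighborhood of $F$. Then $F+he\in\mathcal Z$ for all sufficiently small scalar functions $h$. Let $u_h\in\cV$ be a corresponding function. Take two such functions $h,h'$ and a point $z\in W$, and put
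\[
X=F(z)+h(z)e,\qquad X'=F(z)+h'(z)e,\qquad s=|X-X'| .
\]
For small $h,h'$ we have $s\le1/i$. So \eqref{eq:concave} gives
\[
u_h(X')\le u_h(X)-s^2/i,\qquad u_{h'}(X)\le u_{h'}(X')-s^2/i .
\]
Adding these inequalities, we find
\begin{equation}\label{eq:separate}
\|h-h'\|_{C^0(W)}^2\le i\,\|u_h-u_{h'}\|_{C^0}.
\end{equation}

In case (i), choose $k$ affine functions on $\R^{n+1}$ whose restrictions $z_1,\dots,z_k$ map a subset of $W$ onto $[-1,1]^k$. Let $T_j$ denote the Chebyshev polynomials. For a large integer $p$, consider
\[
h=C_2^{-p}\sum_{0\le\beta_1,\dots,\beta_k<p}\omega_\beta\,T_{\beta_1}(z_1)\cdots T_{\beta_k}(z_k),\qquad \omega_\beta\in\{1,\dots,2^p\}.
\]
The $z_j$ are bounded on the complex neighborhood, so these functions are uniformly small in $\cO$ if $C_2$ is large. There are $2^{p^{k+1}}$ of them. By orthogonality, any two differ by at least $2^{-k/2}C_2^{-p}$ in $C^0(W)$.

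By \eqref{eq:separate}, the corresponding $u_h$ lie in different sets of the cover in Lemma \ref{lem:entropy}, once $J$ is a large fixed multiple of $p$. Hence $p^{k+1}\lesssim p^{1+n/2}$ for all large $p$, which contradicts $k>n/2$.

In case (ii), there is $\ell$ such that every $h$ with small $C^\ell$ norm is allowed. Place $p^k$ disjoint bump functions in $W$, of width comparable to $p^{-1}$ and of height $p^{-\ell-1}$. Their subsums give $2^{p^k}$ allowed functions, any two of which differ by $p^{-\ell-1}$. Now \eqref{eq:separate} and Lemma \ref{lem:entropy} give $p^k\lesssim(\log p)^{1+n/2}$, again a contradiction.
\end{proof}

\appendix

\section{Commutator estimates}\label{app}

A \textbf{word} of length $j$ is a product of $j$ operators taken from $Y_1,\dots,Y_k$ and their adjoints. It has norm at most $1$ on $\cH_s$, and it shifts the degree by a fixed integer of absolute value at most $j$.

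\begin{lemma}\label{lem:words}
Let $W_1,W_2$ be words of length at most $j$, where $j\ge1$. Let $\sigma_1,\sigma_2$ be real $C^1$ functions on $[1,\infty)$ with $|\sigma_i(\lambda)|\le\lambda^2$, and put $Z_i=W_i\sigma_i(\Lambda)$. Then, for polynomial $u$,
\[
\|Z_1u\|+\|Z_1^*u\|\le Cj^2\|\Lambda^2u\|,\qquad |\langle Z_1u,u\rangle|\le Cj\|\Lambda u\|^2 .
\]
If in addition $|\sigma_i'(\lambda)|\le\lambda$, then
\[
|\langle[Z_1,Z_2^*]u,u\rangle|\le Cj^6\|\Lambda^{3/2}u\|^2 .
\]
The constant $C$ is absolute.
\end{lemma}

\begin{proof}
If two eigenvalues of $\Lambda$ differ by at most $j$, their ratio is at most $1+j$. This and the Cauchy--Schwarz inequality give the first two estimates.

For the last one, we restrict $[Z_1,Z_2^*]$ to the eigenspace $\Lambda=\lambda$. If $\lambda\le4j$, each of the two products has norm at most $(6j)^4$.

If $\lambda>4j$, all the eigenvalues of $\Lambda$ that occur lie in $[\lambda/2,3\lambda/2]$. Replacing each $\sigma_i(\Lambda)$ by the number $\sigma_i(\lambda)$ makes an error of norm at most $Cj\lambda^3$. What remains is $\sigma_1(\lambda)\sigma_2(\lambda)[W_1,W_2^*]$. The $Y_i$ commute with each other, and so do the $Y_i^*$. By \eqref{eq:shift} and the Leibniz rule, $[W_1,W_2^*]$ has norm at most $Cj^2/\lambda$ on this eigenspace.

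In both cases the restriction of $[Z_1,Z_2^*]$ has norm at most $Cj^4\lambda^3$. This operator shifts the degree by a fixed integer of absolute value at most $2j$. So the Cauchy--Schwarz inequality gives the last estimate.
\end{proof}

\end{document}
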